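# Absence of singular spectrum above the ground state energy in semi-relativistic QED

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study atoms and molecules described by the spinless semi-relativistic Pauli–Fierz operator. If the system binds and the ultraviolet cut-off function has no zeros, we prove that the spectrum is purely absolutely continuous on the whole half-line above the ground state energy, including the ionization threshold and the ionization continuum. For a sharp cut-off at $\Lambda$ the same holds up to $2\Lambda$ above the threshold. The charge may take any non-zero value, and neither an infra-red regularization nor a golden rule condition is imposed. For hydrogen-like atoms with Coulomb coupling constant below $2/\pi$ the binding condition always holds.

## 1. Introduction

When an atom is coupled to the quantized radiation field, its ground states are expected to be the only stationary states that survive. The rest of the spectrum should be purely absolutely continuous, apart from exceptions forced by permutation symmetry; see, e.g., the introduction of [FGSi]. In non-relativistic quantum electrodynamics (QED), ground states are known to exist at all couplings [GLL, LL].

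The rest of the spectrum has mostly been studied perturbatively. For small charge, and under a golden rule condition, absolute continuity away from the ground state energy and the thresholds is proved in [BFS1, BFS2, BFSS]. A neighborhood of the ground state energy is treated in [FGSi]. At arbitrary coupling there are the explicitly solvable harmonic dipole model [A] and the Mourre theory of [GGM]. The latter concerns confined particles with an infra-red regularized interaction and does not exclude excited eigenvalues. We know of no published result that covers the ionization threshold and the continuum above it at arbitrary coupling. There, eigenvectors need not decay exponentially, and conjugate operator methods require control of the dispersion relation of the dressed electron.

For a relativistic kinetic energy, Könenberg, Matte, and Stockmeyer [KMS], building on [MS], proved binding and the existence of ground states of hydrogen-like atoms at all couplings. We consider the spinless version of their operator, which appears in [FGSc], for any number of electrons:
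$$H=\sum_{j=1}^N\sqrt{(-i\nabla_j+\mathbf A(\mathbf x_j))^2+1}+V+H_f .$$
Our main theorem establishes the expected picture above the ground state energy, at all energies and all couplings.

The proof compares a vector $\psi$ in the singular subspace with a localized state $\chi$ of lower energy. The vector $\psi$ emits no photons. Two-photon amplitudes from $\psi$ to $\chi$ are analytic in the photon frequencies, because $\chi$ is localized and the electrons are slower than light. No decay of $\psi$ is needed for this. Hence the amplitudes also vanish when one of the photons is absorbed. At high frequencies they reduce to the Thomson vertex, which is local in time, so the argument can be iterated. We obtain $\langle\chi,B\psi\rangle=0$ for all $B$ in the Lie algebra generated by these vertices, and we show that this Lie algebra is weakly dense among all observables.

Continuing retarded commutators from emission to absorption is the crossing argument of dispersion theory [GGT]. Our use of it is in the spirit of the Reeh–Schlieder theorem [RS]. The role of the electron's subluminal speed and of asymptotic vacua is explained in [FGSc].

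*The article is organized as follows.* Section 2 defines the model and states the results. Section 3 collects estimates on the kinetic energy, and Section 4 treats binding and localization. Section 5 proves the main theorem, up to an algebraic statement established in Section 6.

## 2. Definition of the model and main results

The Hilbert space is $\mathcal H=L^2(\mathbb R^{3N})\otimes\mathcal F$, where $\mathcal F$ is the bosonic Fock space over $\mathcal K=L^2(\mathbb R^3\times\mathbb Z_2)$. We write $x=(\mathbf x_1,\dots,\mathbf x_N)$, $\omega=|\mathbf k|$, $H_f=d\Gamma(\omega)$, and
$$\mathbf A(\mathbf x)=a(\mathbf G_{\mathbf x})+a^*(\mathbf G_{\mathbf x}),\qquad \mathbf G_{\mathbf x}(k)=-\frac{e\,\varkappa(\omega)}{2\pi\sqrt\omega}\,\boldsymbol\varepsilon(k)\,e^{-i\mathbf k\cdot\mathbf x},$$
with the usual transversal polarization vectors $\boldsymbol\varepsilon(k)$. Let $T_0=\sum_j(1-\Delta_j)^{1/2}$.

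**Hypothesis 2.1.** (i) The charge $e$ is real and non-zero. The function $\varkappa$ is real, bounded, and rapidly decreasing. For some $\Lambda\in(0,\infty]$, it is continuous and non-zero on $(0,\Lambda)$ and vanishes on $[\Lambda,\infty)$.

(ii) $V\in L^2_{\rm loc}(\mathbb R^{3N})$ is real and permutation symmetric. As forms, $|V|\le CT_0$ and $V_-\le\theta T_0+C$ for some $\theta<1$, where $V_-=\max\{-V,0\}$.

Gaussian and sharp cut-offs are both admitted. By Kato's inequality and localization, so is the molecular potential
$$V=-\sum_{j,l}\frac{\gamma_l}{|\mathbf x_j-\mathbf r_l|}+\sum_{i<j}\frac{\gamma_0}{|\mathbf x_i-\mathbf x_j|},\tag{2.1}$$
with finitely many distinct $\mathbf r_l$, $0<\gamma_l<2/\pi$ for $l\geq1$, and $\gamma_0\ge0$.

Put
$$\mathbf P_j=-i\nabla_j+\mathbf A(\mathbf x_j),\quad \mathbf P=\sum_j\mathbf P_j,\quad T_j=(\mathbf P_j^2+1)^{1/2},\quad T=\sum_jT_j .$$
Let $\mathcal D$ be the algebraic tensor product of $C_0^\infty(\mathbb R^{3N})$ and the finite particle vectors with bounded, compactly supported components. The operator $\sum_j\mathbf P_j^2+H_f$ is self-adjoint on its free domain [Hi, HH]. By Nelson's commutator theorem, $\mathbf b\cdot\mathbf P_j$, $\mathbf b\cdot\mathbf P$, $\mathbf P_j^2$, and $\sum_j\mathbf P_j^2$ are therefore essentially self-adjoint on $\mathcal D$. The fields $\mathbf A(\mathbf x)$ commute with each other, and
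$$e^{i\mathbf b\cdot\mathbf P_j}=\exp\Big(i\int_0^1\mathbf b\cdot\mathbf A(\mathbf x_j+u\mathbf b)\,du\Big)\,e^{\mathbf b\cdot\nabla_j}.\tag{2.2}$$
By (2.2) and Trotter's formula, the $T_j$ commute and satisfy the diamagnetic inequality. Hence Hypothesis 2.1(ii) also holds with $T$ in place of $T_0$.

We define $H=T+V+H_f$ as a form sum on $\mathcal Q=D(T^{1/2})\cap D(H_f^{1/2})$, with form norm $\|\cdot\|_{\mathcal Q}$. Fix an irreducible representation $\tau$ of the permutation group, and let $\mathcal H_\tau\neq\{0\}$ be its isotypic subspace. Set $H_\tau=H|_{\mathcal H_\tau}$, $E=\inf\operatorname{spec}H_\tau$, and
$$\Sigma=\lim_{R\to\infty}\inf\big\{\langle\Psi,H\Psi\rangle:\ \Psi\in\mathcal Q\cap\mathcal H_\tau,\ \|\Psi\|=1,\ \Psi=0\text{ for }|x|<R\big\}.$$
The *binding condition* is $E<\Sigma$.

**Theorem 2.2 (Absence of singular spectrum).** *Assume Hypothesis 2.1 and $E<\Sigma$. Then $\operatorname{spec}H_\tau=[E,\infty)$, and this spectrum is purely absolutely continuous in $(E,\Sigma+2\Lambda)$. In particular, if $\Lambda=\infty$, then $H_\tau$ has no singular continuous spectrum and each of its eigenvectors is a ground state.*

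**Theorem 2.3 (Binding).** *The binding condition holds in the following cases.*

*(a) $N=1$, $V$ is given by (2.1), and $e$ and $\varkappa$ are arbitrary.*

*(b) $N$ is arbitrary, $T_0+V$ satisfies the binding condition for the type $\tau$, and $|e|$ is small.*

These theorems are proved in Sections 5 and 4, respectively. Together they give the following unconditional statement.

**Corollary 2.4.** *Let $N=1$, $V=-\gamma/|\mathbf x|$, $0<\gamma<2/\pi$, and $e\ne0$. For a Gaussian cut-off, $H$ is purely absolutely continuous in $(E,\infty)$. For a sharp cut-off at $\Lambda$, it is purely absolutely continuous in $(E,\Sigma+2\Lambda)$.*

**Remark 2.5.** (i) The choice of $\tau$ covers electrons with any fixed total spin that is not coupled to the field. Fixing $\tau$ is necessary, since a ground state of one symmetry type may be an excited eigenvector of $H$.

(ii) We do not cover the term $\boldsymbol\sigma\cdot\mathbf B$ that [KMS] include under the square root. The velocity bound (3.5) is not available in its presence.

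(iii) For $N>1$ and large $e$, binding remains a hypothesis, as it is in [GLL].

Photons with $\omega\ge\Lambda$ are decoupled and add only absolutely continuous spectrum. From now on we therefore restrict $\mathcal K$ to $\{\omega<\Lambda\}$. Integrals of operators are understood weakly.

## 3. The kinetic energy

### 3.1. Expansion of the square root

Write $R_s=(T_j^2+s)^{-1}$ and $dm(s)=\pi^{-1}s^{1/2}ds$ on $(0,\infty)$. Below, $\boldsymbol\xi$ is a bounded, smooth, divergence-free complex vector field on $\mathbb R^3$, and $w$ is a bounded function. Both are evaluated at $\mathbf x_j$, so that $\boldsymbol\xi\cdot\mathbf P_j=\mathbf P_j\cdot\boldsymbol\xi$. For small $\boldsymbol\xi$ and $w$, with $U=2\boldsymbol\xi\cdot\mathbf P_j+\boldsymbol\xi^2+w$,
$$\sqrt{(\mathbf P_j+\boldsymbol\xi)^2+1+w}-T_j=\sum_{n\ge1}(-1)^{n+1}\int R_s(UR_s)^n\,dm .\tag{3.1}$$
All terms except the one linear in $\boldsymbol\xi$ converge in norm. The first order terms define the current and the *Thomson vertex*,
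$$J(\boldsymbol\xi)=\sum_j\int R_s\,2\boldsymbol\xi\cdot\mathbf P_j\,R_s\,dm,\qquad X(w)=\sum_j\int R_s\,w\,R_s\,dm .$$
We put $X_{\mathbf q}=X(e^{i\mathbf q\cdot\mathbf x})$. Let $\partial_{\boldsymbol\xi}$ denote the derivative under $\mathbf P_j\to\mathbf P_j+\boldsymbol\xi$. Then $\Gamma(\boldsymbol\xi_1,\boldsymbol\xi_2):=\partial_{\boldsymbol\xi_1}J(\boldsymbol\xi_2)$ equals
$$X(2\boldsymbol\xi_1\cdot\boldsymbol\xi_2)-4\sum_j\int R_s\big(\boldsymbol\xi_1\!\cdot\!\mathbf P_j\,R_s\,\boldsymbol\xi_2\!\cdot\!\mathbf P_j+\boldsymbol\xi_2\!\cdot\!\mathbf P_j\,R_s\,\boldsymbol\xi_1\!\cdot\!\mathbf P_j\big)R_s\,dm .\tag{3.2}$$
We shall also use the identity
$$\int R_sYR_s\,dm=\int_0^\infty e^{-uT_j}Ye^{-uT_j}\,du .\tag{3.3}$$

Let $\Theta=(H_f+c)^{1/2}$ with $c$ large. Let $W$ be either $\Theta$ or $e^F$, where $F$ is real and smooth with small gradient. Then $W\mathbf P_jW^{-1}=\mathbf P_j+\mathbf r$ with $\mathbf r$ bounded and small. For $W=\Theta$ this is [KMS, Lemma 3.1(i)], which gives $\|\mathbf r\|=O(c^{-1/2})$.

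**Lemma 3.1.** *Uniformly in $s\ge0$,*
$$\|WR_sW^{-1}-R_s\|\le\frac{C\|\mathbf r\|}{(1+s)^{3/2}},\qquad \|W\mathbf P_jR_sW^{-1}-\mathbf P_jR_s\|\le\frac{C\|\mathbf r\|}{1+s},$$
*and likewise for $R_s\mathbf P_j$. In particular, $R_s$ has norm $O((1+s)^{-1})$ on $\mathcal Q$, and $X_{\mathbf q}$ is bounded on $\mathcal Q$.*

*Proof.* We have $(\mathbf P_j+\mathbf r)^2+1+s=R_s^{-1/2}(1+K)R_s^{-1/2}$ with $\|K\|\le C\|\mathbf r\|(1+s)^{-1/2}$. The inverse of this operator is $WR_sW^{-1}$, as one checks using the core $\mathcal D$. Now expand $(1+K)^{-1}$. ∎

For a family $(\boldsymbol\xi_y)$ indexed by a measure space, put $[\![\boldsymbol\xi]\!]^2=\sup_{\mathbf x}\int|\boldsymbol\xi_y(\mathbf x)|^2dy$.

**Lemma 3.2.** *(i) $\int\|J(\boldsymbol\xi_y)\varphi\|^2dy\le N^2[\![\boldsymbol\xi]\!]^2\|\varphi\|^2$. In particular, $\|J(\boldsymbol\xi)\|\le N\|\boldsymbol\xi\|_\infty$.*

*(ii) If $\boldsymbol\xi_y=\operatorname{curl}\mathbf c_y$ and $[\![\boldsymbol\xi]\!]+\Omega[\![\mathbf c]\!]\le1$, then*
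$$\Big(\int\|R_s\,\boldsymbol\xi_y\cdot\mathbf P_j\,R_s\varphi\|^2dy\Big)^{1/2}\le C\,\Omega^{-1/6}(1+s)^{-13/8}\|\varphi\|_{\mathcal Q}.$$

*Proof.* (i) The map $\varphi\mapsto(\boldsymbol\xi_y\cdot\mathbf P_j\varphi)_y$ is bounded by $[\![\boldsymbol\xi]\!]$ from $D(T_j)$ to $L^2(dy;\mathcal H)$. It has the same bound from $\mathcal H$ to $L^2(dy;D(T_j)^*)$. Interpolate, and use (3.3) together with $2\int_0^\infty\|T_j^{1/2}e^{-uT_j}\varphi\|^2du=\|\varphi\|^2$.

(ii) Since $\|\mathbf P_jR_s\varphi\|\le C(1+s)^{-3/4}\|\varphi\|_{\mathcal Q}$, the left side is at most $C(1+s)^{-7/4}\|\varphi\|_{\mathcal Q}$. On the other hand, with $\mathbf B=\operatorname{curl}\mathbf A$,
$$\boldsymbol\xi\cdot\mathbf P_j=i\sum_{l,m,n}\epsilon_{lmn}P_{j,m}\,c_n\,P_{j,l}+\mathbf c\cdot\mathbf B(\mathbf x_j).$$
As $\mathbf B\Theta^{-1}$ is bounded, Lemma 3.1 gives the second bound $C\Omega^{-1}(1+s)^{-1}\|\varphi\|_{\mathcal Q}$. Take the geometric mean with weights $5/6$ and $1/6$. ∎

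### 3.2. Commutators with the field

Let $f\in\mathcal K$ be bounded with compact support in $\{0<\omega<\Lambda\}$, and put $\boldsymbol\xi_f(t,\mathbf x)=\langle e^{-it\omega}f,\mathbf G_{\mathbf x}\rangle$. Conjugation by $e^{a^*(f)-a(f)}$ adds $2\operatorname{Re}\boldsymbol\xi_f(0)$ to $\mathbf A$. Differentiating in the directions $f$ and $if$ gives
$$[a(f),Y]=\partial_{\boldsymbol\xi_f(0)}Y,\qquad[a(f),H]=a(\omega f)+J(\boldsymbol\xi_f(0)).$$
Here $Y$ is $J(\boldsymbol\xi)$, $X(w)$, or a derivative of these, and $Y$ preserves $D(a(f))$. The second identity holds as a form on $D(H)$.

Write $\alpha_t(Y)=e^{itH}Ye^{-itH}$ and $a_t=\alpha_t(a(e^{-it\omega}f))$. Then $a_t$ and $a_t^*$ are bounded from $\mathcal Q$ to $\mathcal H$, uniformly in $t$, and
$$a_t=a_r+i\int_t^r\alpha_u\big(J(\boldsymbol\xi_f(u))\big)\,du .\tag{3.4}$$

### 3.3. A speed limit

For a constant vector $\mathbf b$, write $J(\mathbf b)=\sum_j\mathbf b\cdot\mathbf v_j$. If $|\mathbf n|=1$, then operator monotonicity gives $\pm\mathbf n\cdot\mathbf P_j\le(T_j^2-1)^{1/2}\le T_j-\frac12T_j^{-1}$. Hence, by (3.3),
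$$\pm\mathbf n\cdot\mathbf v_j\le1-\tfrac12T_j^{-2}.\tag{3.5}$$
In particular, $T_j(\mathbf q)=e^{-i\mathbf q\cdot\mathbf x_j}T_je^{i\mathbf q\cdot\mathbf x_j}$ satisfies $\|T_j(\mathbf q)-T_j\|\le|\mathbf q|$. The next lemma is an estimate of Combes–Thomas type [CT]. It matters that the constant $1+\delta$ exceeds one.

**Lemma 3.3.** *There is $c>0$ with the following property. Let $\lambda\ge1$, $\delta=c\lambda^{-2}$, $|\operatorname{Re}z|\le\lambda$, and $0<|\operatorname{Im}z|\le\delta$. If $g\in\mathbb R^{3N}$ satisfies $\sum_j|\mathbf g_j|\le(1+\delta)|\operatorname{Im}z|$, then*
$$\|e^{g\cdot x}(H-z)^{-1}e^{-g\cdot x}\|\le(\delta|\operatorname{Im}z|)^{-1}.$$

*Proof.* By (3.1), $H(p)=e^{-ip\cdot x}He^{ip\cdot x}$ extends analytically to small complex $p$, with $\|H(p)-H-\sum_j\mathbf p_j\cdot\mathbf v_j\|\le C|p|^2$.

Let $\|\varphi\|=1$ and $\|(H(ig)-z)\varphi\|\le1$. Taking the real part of the expectation gives $\langle\varphi,T_j\varphi\rangle\le C\lambda$. Jensen's inequality then gives $\langle\varphi,T_j^{-2}\varphi\rangle\ge2c_0\lambda^{-2}$ for some $c_0>0$. By (3.5), for small $c$,
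$$|\operatorname{Im}\langle\varphi,(H(ig)-z)\varphi\rangle|\ge|\operatorname{Im}z|\,\big(1-(1+\delta)(1-c_0\lambda^{-2})-C\delta\big)\ge\delta|\operatorname{Im}z| .$$
The adjoint obeys the same bound, so $H(ig)-z$ is invertible. Analytic continuation in $p$ identifies its inverse with the conjugated resolvent. ∎

Given unit vectors $\mathbf n_1,\mathbf n_2$, let $|x|_*=\max_{i,j}|\mathbf n_i\cdot\mathbf x_j|$, and let $\mathcal H_\gamma$ be the space with norm $\|e^{\gamma|x|_*}\Psi\|$. For $\gamma\ge0$ this norm is equivalent to the largest of the norms $\|e^{\pm\gamma\mathbf n_i\cdot\mathbf x_j}\Psi\|$, and $\mathcal H_{-\gamma}$ is the dual space. Thus Lemma 3.3 bounds the resolvent on $\mathcal H_\gamma$ for $|\gamma|\le(1+\delta)|\operatorname{Im}z|$.

**Lemma 3.4.** *Let $\boldsymbol\xi_i=\boldsymbol\varepsilon_ie^{-i\omega_i\mathbf n_i\cdot\mathbf x}$ with $\boldsymbol\varepsilon_i\perp\mathbf n_i$ and $|\boldsymbol\varepsilon_i|\le1$. Assume that $\kappa_i=|\operatorname{Im}\omega_i|$, $|\gamma|$, and $|\gamma'|$ are small. Then:*

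- *$X_{\mathbf q}$ and $e^{itH}$ are bounded on $\mathcal H_\gamma$, locally uniformly in $t$;*
- *$J(\boldsymbol\xi_i)$ and $\partial_{\boldsymbol\xi_i}X_{\mathbf q}$ map $\mathcal H_\gamma$ to $\mathcal H_{\gamma'}$ if $\gamma'\le\gamma-\kappa_i$;*
- *$\Gamma(\boldsymbol\xi_1,\boldsymbol\xi_2)$ and $\partial_{\boldsymbol\xi_1}\partial_{\boldsymbol\xi_2}X_{\mathbf q}$ do so if $\gamma'\le\gamma-\kappa_1-\kappa_2$.*

*The norms are polynomially bounded in $\omega_1,\omega_2$. The operators are analytic in these variables where the inequalities are strict.*

*Proof.* For $e^{itH}$, use that $H(ig)-H$ is bounded. For all other operators except $J$, Lemma 3.1 shows that the defining integrals converge in the weighted norms. It also shows that $\mathbf v_j$ is bounded on $\mathcal H_\gamma$. Finally,
$$J(\boldsymbol\xi)=\sum_j\Big(\boldsymbol\xi\cdot\mathbf v_j+\int[R_s,\boldsymbol\xi]\cdot2\mathbf P_jR_s\,dm\Big),$$
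and $[R_s,\boldsymbol\xi_i]=R_s[\boldsymbol\xi_i,\mathbf P_j^2]R_s$ has weighted norm $O((1+|\omega_i|)^2(1+s)^{-3/2})$. ∎

### 3.4. Fast electrons

**Lemma 3.5.** *Let $\Phi(x)$ be real and smooth with bounded first and second derivatives. Put $\mathbf u=\nabla_j\Phi$ and $T_j^M=e^{-iM\Phi}T_je^{iM\Phi}$. For $\varphi\in\mathcal D$, we have $T_j^M\varphi/M\to|\mathbf u|\varphi$ as $M\to\infty$. If $\mathbf u$ is a constant unit vector near the support of $\varphi$, then $(T_j^M-M)\varphi\to\mathbf u\cdot\mathbf P_j\varphi$.*

*Proof.* Put $Y=T_j^M/M$. Since $Y^2\to|\mathbf u|^2$ on $\mathcal D$, we have $Y\to|\mathbf u|$ in the strong resolvent sense. Both claims now follow from $(Y-1)\varphi=(Y+1)^{-1}(Y^2-1)\varphi$. ∎

The same argument shows that $T_j(\mathbf q)/|\mathbf q|\to1$ on $\mathcal D$ as $|\mathbf q|\to\infty$.

## 4. Binding and localization

*Proof of Theorem 2.3.* (a) We follow [HS]. Let $E^0=\inf\operatorname{spec}(T+H_f)$, so that $\Sigma\ge E^0$. Take normalized $\Psi\in\mathcal Q$ and normalized real $u\in C_0^\infty(\mathbb R^3)$. Let $\Psi_{\mathbf y}$ be the translate of $\Psi$ in both the electron and photon variables. Then $\int\|u\Psi_{\mathbf y}\|^2d\mathbf y=1$, and
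$$\int\langle u\Psi_{\mathbf y},Hu\Psi_{\mathbf y}\rangle\,d\mathbf y=\int|\hat u(\mathbf q)|^2\langle\Psi,(T(\mathbf q)+H_f)\Psi\rangle\,d\mathbf q+\langle u,Vu\rangle .$$
Operator concavity gives $\frac12(T(\mathbf q)+T(-\mathbf q))\le(T^2+\mathbf q^2)^{1/2}\le T+\mathbf q^2/2$. Since $|\hat u|$ is even, $E\le E^0+\inf\operatorname{spec}(-\frac12\Delta+V)<E^0$.

(b) Let $T_{0,j}$ and $R_s^0$ denote $T_j$ and $R_s$ at $e=0$. For $\varphi\in D(T_j)\cap D(\Theta)$,
$$\langle\varphi,(T_j-T_{0,j})\varphi\rangle=\int\big(\langle\mathbf P_jR_s\varphi,\mathbf AR_s^0\varphi\rangle+\langle\mathbf AR_s\varphi,-i\nabla_jR_s^0\varphi\rangle\big)\,dm .$$
By Lemma 3.1 this is bounded by $C|e|\,\|\Theta\varphi\|\,(\|T_j^{1/2}\varphi\|+\|T_{0,j}^{1/2}\varphi\|)$. Regularization with $(1+\epsilon T_j^2)^{-1}$ or $(1+\epsilon T_{0,j}^2)^{-1}$ extends the bound to the form domains. Hence $E$ and $\Sigma$ are continuous at $e=0$. ∎

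The first part of the next lemma adapts the localization argument of [BFS1, G, MS].

**Lemma 4.1.** *(i) If $\mu<\Sigma$, then $e^{\beta|x|}\mathbb 1_{(-\infty,\mu]}(H_\tau)$ is bounded for some $\beta>0$. (ii) $\operatorname{spec}H_\tau=[E,\infty)$.*

*Proof.* (i) Fix $\mu'\in(\mu,\Sigma)$. Choose a smooth radial partition $\theta_1^2+\theta_2^2=1$ with $\theta_2=0$ for $|x|<R$ and $\theta_1=0$ for $|x|>2R$. Fourier transformation and $\|T_j(\mathbf q)-T_j\|\le|\mathbf q|$ give $\|[T,\theta_i]\|=O(1/R)$. Hence $H'=H_\tau+C\theta_1^2\ge\mu'$ for large $R$ and $C$. With $\Pi'=\mathbb 1_{(-\infty,\mu]}(H_\tau)$, it follows that
$$\Pi'=C\int_0^\infty e^{-tH'}\theta_1^2\,\Pi' e^{tH}dt .$$
Let $F$ be bounded, smooth, and radial with $|\nabla F|\le\beta$. The expansion in the proof of Lemma 3.1 gives $|\langle\varphi,(e^FTe^{-F}-T)\varphi\rangle|\le C\beta\|\varphi\|_{\mathcal Q}^2$. For small $\beta$ we thus have $\|e^Fe^{-tH'}e^{-F}\|\le e^{-t(\mu+\mu')/2}$. Insert this above and let $F$ increase to $\beta(1+|x|^2)^{1/2}$.

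(ii) Let $\Psi$ be a unit vector in the spectral subspace of a short interval around $\lambda\in\operatorname{spec}H_\tau$. Let $f$ be a unit vector supported in a small ball around a point with $\omega=\omega_0\in(0,\Lambda)$. By Subsection 3.2,
$$(H-\lambda-\omega_0)a^*(f)\Psi=a^*(f)(H-\lambda)\Psi+a^*((\omega-\omega_0)f)\Psi+J(\boldsymbol\xi_f(0))^*\Psi .$$
The right side tends to zero as the interval and the ball shrink, while $\|a^*(f)\Psi\|\ge1$. So $\lambda+\omega_0\in\operatorname{spec}H_\tau$. ∎

## 5. Absence of singular spectrum

### 5.1. Outline of the proof

Let $I$ be a bounded open interval with $\sup I<\Sigma$. Let $I_{\rm s}$ be a compact interval such that $I_{\rm s}-\bar I\subset(0,2\Lambda)$, and fix $\nu_0>\max(I_{\rm s}-\bar I)$. Put $\Pi=\mathbb 1_I(H_\tau)$. Let $\Pi_{\rm s}$ be the projection onto the singular subspace of $H_\tau$ with energies in $I_{\rm s}$; this subspace includes the eigenvectors. Define
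$$\mathcal S=\{B\in\mathcal B(\mathcal H):\ \Pi B\Pi_{\rm s}=0\}.$$
Let $\mathfrak B$ be the algebra of polynomials in the operators $\alpha_t(X_{\mathbf q})$. Its elements commute with permutations. They and their adjoints are bounded on $\mathcal Q$.

**Proposition 5.1.** *Let $|\mathbf q|>\nu_0$ and $t\in\mathbb R$. Then:*

*(a) $\alpha_t(X_{\mathbf q})\in\mathcal S$;*

*(b) if $B\in\mathfrak B\cap\mathcal S$, then $[\alpha_t(X_{\mathbf q}),B]\in\mathcal S$.*

**Proposition 5.2.** *Let $\mathfrak g$ be the weak-∗ closed complex Lie algebra generated by the $\alpha_t(X_{\mathbf q})$ with $t\in\mathbb R$ and $|\mathbf q|>\nu_0$. Then $\mathfrak g$ consists of all bounded operators that commute with permutations.*

*Proof of Theorem 2.2 by means of Propositions 5.1 and 5.2.* Given $\lambda\in(E,\Sigma+2\Lambda)$, choose $\eta\in(E,\Sigma)$ with $0<\lambda-\eta<2\Lambda$. Take short intervals $I$ and $I_{\rm s}$ centered at $\eta$ and $\lambda$. By Lemma 4.1(ii), $\Pi\ne0$.

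Proposition 5.1 and induction show that $\mathcal S$ contains all iterated commutators of the generators of $\mathfrak g$. Since $\mathcal S$ is weak-∗ closed, $\mathfrak g\subset\mathcal S$. By Proposition 5.2, $\mathfrak g$ is a von Neumann algebra that acts as a factor on $\mathcal H_\tau$ and contains $\Pi$ and $\Pi_{\rm s}$. Thus $\Pi\,\mathfrak g\,\Pi_{\rm s}=0$ forces $\Pi_{\rm s}=0$. ∎

The rest of this section proves Proposition 5.1.

### 5.2. Singular states emit no photons

The *Abel means* of a function $F$ are $\sigma\int_0^\infty e^{-\sigma t}F(\pm t)\,dt$, where $\sigma>0$.

**Lemma 5.3.** *For $\psi\in\operatorname{Ran}\Pi_{\rm s}$, both Abel means of $\|a_t\psi\|^2$ tend to zero as $\sigma\to0$.*

*Proof.* Plancherel's theorem in the variable $\omega$ gives
$$\int_{\mathbb R}\|a(e^{is\omega}f)\varphi\|^2ds\le C_f\|H_f^{1/2}\varphi\|^2.\tag{5.1}$$
Let $\zeta$ be a weak limit, along a sequence $\sigma\to0$, of the Abel means of $\mathbb 1_{I_{\rm s}}(H)a_t^*a_t\psi$. By the Cauchy–Schwarz inequality and a shift of $t$, the quantity $|\langle e^{-isH}\psi,\zeta\rangle|^2$ is at most a constant times the lower limit of the Abel means of $\|a(e^{i(s-t)\omega}f)e^{-itH}\psi\|^2$.

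By Fatou's lemma and (5.1), $\langle e^{-isH}\psi,\zeta\rangle$ is square integrable in $s$. It is also the Fourier transform of a singular complex measure, so it vanishes. At $s=0$ this gives $\langle\psi,\zeta\rangle=0$. ∎

### 5.3. Crossing

Consider two waves $\boldsymbol\xi_i(t,\mathbf x)$, each a plane wave $\boldsymbol\varepsilon_ie^{i\omega_i(t-\mathbf n_i\cdot\mathbf x)}$ or a superposition of such waves. Write
$$\nu=\omega_1+\omega_2,\qquad J_i(t)=\alpha_t(J(\boldsymbol\xi_i(t))),\qquad\Gamma(t)=\alpha_t(\Gamma(\boldsymbol\xi_1(t),\boldsymbol\xi_2(t))).$$
We call
$$\boldsymbol\xi(t,\mathbf x)=\int d\omega\int_{S^2}d\mathbf n\ \varphi(\omega)\,\boldsymbol\varepsilon(\mathbf n)\,e^{i\omega(t-\mathbf n\cdot\mathbf x)}$$
an *emission wave* if $\varphi\in C_0^\infty((0,\Lambda))$ and $\boldsymbol\varepsilon(\mathbf n)\perp\mathbf n$ is bounded and measurable. By Hypothesis 2.1(i), every emission wave is of the form $\boldsymbol\xi_f$. For two emission waves, let $a_t^{(1)},a_t^{(2)}$ be the operators of Subsection 3.2. Then (3.4) gives
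$$[a_t^{(1)},J_2(r)]=\Gamma(r)+i\int_t^r[J_1(r'),J_2(r)]\,dr' .\tag{5.2}$$
For arbitrary waves, we define the first amplitude by
$$\mathcal A_\sigma=\int_{\mathbb R}dr\ \Pi\Big(\Gamma(r)+i\int_{-\infty}^re^{\sigma(r'-r)}[J_1(r'),J_2(r)]\,dr'\Big)\Pi_{\rm s}.\tag{5.3}$$

Next, fix $B\in\mathfrak B\cap\mathcal S$ and a representation of $B$ as a polynomial. For $Y$ as in Subsection 3.2, set
$$D_i\,\alpha_u(Y)=\alpha_u(\partial_{\boldsymbol\xi_i(u)}Y)+i\int_0^u[J_i(r),\alpha_u(Y)]\,dr ,$$
and extend $D_i$ by the Leibniz rule. This defines $D_iB$ and $D_1D_2B$ for arbitrary waves. These operators involve only times in a bounded interval determined by $B$.

For emission waves, $D_i=[a_0^{(i)},\,\cdot\,]$. In that case (3.4) and (5.2) yield
$$\begin{aligned}[a_t^{(1)},[a_t^{(2)},B]]={}&D_1D_2B+i[K_1,D_2B]+i[K_2,D_1B]+i[K_{12},B]\\&-LB-BL'+K_1BK_2+K_2BK_1,\end{aligned}\tag{5.4}$$
where
$$K_i=\int_t^0J_i(r)\,dr,\qquad K_{12}=\int_t^0\Gamma(r)\,dr,$$
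$$L=\int_t^0dr\int_t^rdr'\,\big(J_1(r')J_2(r)+J_2(r')J_1(r)\big).$$
The operator $L'$ is obtained from $L$ by reversing both products.

Let $I_0\subset I$ be a compact interval and $\Pi_0=\mathbb 1_{I_0}(H_\tau)$. On the right side of (5.4), replace each of $K_1,K_2,K_{12},L,L'$ by its Abel mean over $\pm t>0$. Then multiply by $\Pi_0$ on the left and by $\Pi_{\rm s}$ on the right. We denote the result by $\mathcal M_\sigma^\pm$. It makes sense for arbitrary bounded waves.

**Lemma 5.4.** *There are $\ell,C,c>0$ such that the following holds for plane waves, for almost every $(\mathbf n_1,\mathbf n_2)$ and all transversal $|\boldsymbol\varepsilon_i|\le1$. If $\lambda\ge1$, $0<\sigma<c\lambda^{-2}$, and $\varphi\in C_0^\infty((-\lambda,\lambda)^2)$, then*
$$\Big\|\iint\varphi(\omega_1,\omega_2)\,\mathcal M_\sigma^\pm\,d\omega_1d\omega_2\Big\|\le C\sigma\lambda^\ell\|\varphi\|_{C^\ell}.\tag{5.5}$$
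*The same bound holds for $\mathcal A_\sigma$ if $\varphi$ is supported in $\{0<\nu<2\Lambda\}$. There the frequency integrals are performed before the $r$-integral.*

*Proof.* We treat $\mathcal A_\sigma$ and $\mathcal M_\sigma^-$. For $\mathcal M_\sigma^+$, reverse the direction of time and the signs of the imaginary parts.

*Step 1: Analytic continuation.* For $\operatorname{Im}z<0$, let $\mathcal I_z(Y)=\int_{-\infty}^0e^{izr}\alpha_r(Y)\,dr$. Then
$$\mathcal I_z(\Pi Y)=\frac1{2\pi}\oint(\zeta-H)^{-1}\Pi\,Y\,(H-\zeta-z)^{-1}d\zeta,$$
$$\mathcal I_z(Y\Pi_{\rm s})=-\frac1{2\pi}\oint(H-\zeta+z)^{-1}\,Y\,\Pi_{\rm s}(\zeta-H)^{-1}d\zeta .$$
Choose $\delta=c\lambda^{-2}$ so small that Lemma 3.3 applies to all resolvents below. Let the contours encircle $I$ and $I_{\rm s}$, respectively, at distance $\delta|\operatorname{Im}z|/8$.

Suppose that $|\operatorname{Im}z|\le\delta/2$ and $0\le\gamma\le(1+\delta/2)|\operatorname{Im}z|$. By Lemma 3.3, the first formula then defines a bounded map on operators from $\mathcal H_{-\gamma}$ to $\operatorname{Ran}\Pi$. The second defines a bounded map on operators from $\operatorname{Ran}\Pi_{\rm s}$ to $\mathcal H_{-\gamma}$. The norms of these maps and of their $z$-derivatives are bounded by powers of $\lambda/|\operatorname{Im}z|$.

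Write $J_i=J_i(0)$ and $\Gamma=\Gamma(0)$. For plane waves, the Abel means occurring in $\mathcal M^-_\sigma$ are
$$\Pi K_i=\mathcal I_{\omega_i-i\sigma}(\Pi J_i),\qquad K_i\Pi_{\rm s}=\mathcal I_{\omega_i-i\sigma}(J_i\Pi_{\rm s}),$$
$$\Pi L=\mathcal I_{\nu-i\sigma}(\Pi K_1J_2+\Pi K_2J_1),\qquad L'\Pi_{\rm s}=\mathcal I_{\nu-i\sigma}(J_2K_1\Pi_{\rm s}+J_1K_2\Pi_{\rm s}).$$
Similarly, $\Pi K_{12}=\mathcal I_{\nu-i\sigma}(\Pi\Gamma)$ and $K_{12}\Pi_{\rm s}=\mathcal I_{\nu-i\sigma}(\Gamma\Pi_{\rm s})$.

Now let $\operatorname{Im}\omega_i=-\kappa_i$, where
$$0<\kappa_i<\delta/8,\qquad(1+\delta/2)^{-1}<\kappa_1/\kappa_2<1+\delta/2.\tag{5.6}$$
By Lemmas 3.4 and 4.1(i), $\Pi J_1$ and $\Pi\Gamma$ are bounded on $\mathcal H_{-\gamma}$ for all small $\gamma$. Hence $\Pi K_1$ is bounded on $\mathcal H_{-\kappa_2}$. Each of $J_2$, $D_2B$, and $K_2\Pi_{\rm s}$ maps $\mathcal H$ into that space. The same holds with the indices exchanged. The operators $K_{12}\Pi_{\rm s}$, $L'\Pi_{\rm s}$, and $D_1D_2B$ map into $\mathcal H_{-\kappa_1-\kappa_2}$, on which $\Pi$ is bounded.

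Thus every term of $\mathcal M_\sigma^-$ is bounded and analytic in the wedge (5.6), for $0\le\sigma<\delta/8$. Moreover, $\mathcal M_\sigma^-$ and $\partial_\sigma\mathcal M_\sigma^-$ are bounded there by a power of $\lambda/\kappa_1$.

The integrand of (5.3) is $e^{i\nu r}\alpha_r(Y_\sigma)$, where
$$Y_\sigma=\Pi\Gamma\Pi_{\rm s}+i(\Pi K_1)J_2\Pi_{\rm s}-i\Pi J_2(K_1\Pi_{\rm s}).$$
This function has the same properties for $0<\kappa_1<\delta/8$ and $|\operatorname{Im}\omega_2|<(1+\delta/2)\kappa_1$. That region contains the points with $\nu$ real. At those points, Cauchy's estimates give polynomial bounds on the $\nu$-derivatives at fixed $\omega_1$.

Analytic functions with such bounds have distributional boundary values, with constants controlled by the bounds [Hö, Theorem 3.1.11]. We approach the real axis along $\kappa_1=\kappa_2$ for $\mathcal M^-_\sigma$, and at fixed real $\nu$ for $Y_\sigma$. Two integrations by parts in $\nu$ make the $r$-integrand of $\mathcal A_\sigma$ decay like $r^{-2}$, uniformly in $\sigma$. Consequently, there are distributions $\mathcal M_0^-$ and $\mathcal A_0$ such that $\mathcal M_\sigma^--\mathcal M_0^-$ and $\mathcal A_\sigma-\mathcal A_0$ obey (5.5). It remains to show that these distributions vanish.

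*Step 2: Vanishing for emission waves.* Let $\psi\in\operatorname{Ran}\Pi_{\rm s}$ and $\chi\in\operatorname{Ran}\Pi$. Let $\chi_1$ be a weak limit point of the Abel means of $a_t^{(1)*}\chi$ over $t<0$. By (5.2) and Lemma 5.3, the matrix element of the $r$-integrand of $\mathcal A_0$ equals $\langle\chi_1,J_2(r)\psi\rangle$. Its integral over $[-t,t]$ is $i\langle\chi_1,(a_t^{(2)}-a_{-t}^{(2)})\psi\rangle$. This tends to zero along a sequence $t\to\infty$, again by Lemma 5.3. Hence $\mathcal A_0=0$ on emission waves.

For $\mathcal M_0^-$, take $\chi\in\operatorname{Ran}\Pi_0$ and emission waves with frequencies below $d/3$, where $d=\operatorname{dist}(I_0,\mathbb R\setminus I)$. Expand the left side of (5.4) between $\chi$ and $\psi$. Three of the four terms pair $a_t^{(i)}\psi$ with a uniformly bounded vector, because $B^*$ preserves $\mathcal Q$. Their Abel means tend to zero.

The fourth term is the bounded function
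$$t\longmapsto\langle a_t^{(1)*}\chi,\,a_t^{(2)}B\psi\rangle .$$
Since $B\in\mathcal S$, the vector $B\psi\in\mathcal H_\tau$ has no spectral component in $I$. The Fourier transform of this function is therefore supported in the closure of
$$\{\omega_1+\omega_2+\eta-\eta':\ 0<\omega_i<d/3,\ \eta\in I_0,\ \eta'\notin I\}.$$
This set stays away from zero, so the Abel mean of the fourth term also tends to zero.

In defining $\mathcal M_\sigma^-$ we averaged the two factors of $K_1BK_2$ separately. This does not affect the limit. Indeed, $K_1^*\chi$ is bounded in $t$, and $K_2\psi=i(a_0^{(2)}-a_t^{(2)})\psi$ converges in the mean by Lemma 5.3. The same applies to $K_2BK_1$. Hence $\mathcal M_0^-=0$ on these waves.

*Step 3: Continuation of the zeros.* The functions $\boldsymbol\varepsilon_i(\mathbf n)$ in Step 2 are arbitrary. So, for almost every pair of directions, $\mathcal M_0^-$ vanishes near $(0+,0+)$ and $\mathcal A_0$ vanishes on $(0,\Lambda)^2$.

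An analytic function whose boundary value vanishes on an open set is zero. Thus $\mathcal M_0^-=0$ on the wedge (5.6), for every $\lambda$.

For $\mathcal A_0$, smear in $\nu$ with a test function supported in a short subinterval of $(0,2\Lambda)$. The result is the boundary value of a function analytic in $\omega_1$. It vanishes on a non-empty interval of values of $\omega_1$, and hence identically. Therefore $\mathcal A_0=0$ on $\{0<\nu<2\Lambda\}$. ∎

### 5.4. The high-frequency limit

*Proof of Proposition 5.1.* Choose $\varphi_1,\varphi_2\in C_0^\infty(\mathbb R)$ with $\operatorname{supp}\varphi_1+\operatorname{supp}\varphi_2\subset(-\nu_0,\nu_0)$. For part (a), we also require this set to lie in $(0,2\Lambda)$. Put
$$\check g(t)=\int(\varphi_1*\varphi_2)(\nu)\,e^{i\nu t}d\nu .$$
Let $h$ be a function with $\hat h\in C_0^\infty(\{|\mathbf q|>\nu_0\})$.

For $\mathbf y\in\mathbb R^3$, a coordinate unit vector $\mathbf e$, and large $\Omega$, consider the spherical waves
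$$\boldsymbol\xi_{1,2}=\operatorname{curl}\mathbf c_{1,2},\qquad\mathbf c_{1,2}(t,\mathbf x)=\mathbf e\int\varphi_{1,2}(\omega\mp\Omega)\,e^{i\omega t}\,\frac{\sin\omega\rho}{\omega\rho}\,d\omega,$$
where $\rho=|\mathbf x-\mathbf y|$. They are superpositions of transversal plane waves. Insert them into $\mathcal A_\sigma$ and $\mathcal M_\sigma^\pm$, sum over $\mathbf e$, and integrate against $h(\mathbf y)d\mathbf y$. By Lemma 5.4 the results are $O(\sigma\Omega^{\ell+2})$. With $\sigma=\Omega^{-\ell-3}$ they tend to zero as $\Omega\to\infty$. We now compute the same limits from the time integrals.

The curl of $\mathbf e\sin(\omega\rho)/(\omega\rho)$ equals
$$\frac1\rho\Big(\cos\omega\rho-\frac{\sin\omega\rho}{\omega\rho}\Big)\,\frac{\mathbf x-\mathbf y}{\rho}\times\mathbf e .$$
Integration by parts in $\omega$ gives $|\boldsymbol\xi_i|+\Omega|\mathbf c_i|\le C\rho^{-1}(1+||t|-\rho|)^{-2}$. With respect to the measure $|h(\mathbf y)|d\mathbf y$, we therefore have
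$$[\![\boldsymbol\xi_i(t)]\!]+\Omega[\![\mathbf c_i(t)]\!]\le C(1+|t|)^{-1}.\tag{5.7}$$

Expand the matrix elements between $\chi$ and $\psi$ according to (3.1) and (3.2). In each term, the waves enter either through the product $\boldsymbol\xi_1\cdot\boldsymbol\xi_2$ or through two separate factors $\boldsymbol\xi_i\cdot\mathbf P_j$.

Consider a term with two separate factors. The right-most one occurs in the form $R_s\,\boldsymbol\xi_i\cdot\mathbf P_j\,R_s$. It acts on a vector controlled in $\mathcal Q$, because $e^{itH}$, $X_{\mathbf q}$, $e^{i\mathbf q\cdot\mathbf x_j}$, and $R_s$ preserve $\mathcal Q$. Apply the Cauchy–Schwarz inequality in $\mathbf y$, and use Lemma 3.2(ii) for this factor.

If the other factor forms an operator $J$, estimate its adjoint by Lemma 3.2(i). Otherwise it lies in a norm convergent $s$-integral, and we use $\|\mathbf P_jR_s\|\le(1+s)^{-1/2}$. All $s$-integrals converge. By (5.7), the damped time integrals contribute at most $C(\log\sigma)^2$. Hence these terms are $O(\Omega^{-1/6}(\log\Omega)^2)$ and vanish in the limit.

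The remaining terms depend linearly on
$$w_\Omega(t,\mathbf x)=\sum_{\mathbf e}\int h(\mathbf y)\,\boldsymbol\xi_1\cdot\boldsymbol\xi_2\,d\mathbf y,$$
which is $O((1+|t|)^{-2})$ by (5.7). We use $2\cos\omega_1\rho\,\cos\omega_2\rho=\cos\nu\rho+\cos(\omega_1-\omega_2)\rho$. The second cosine disappears in the limit by the Riemann–Lebesgue lemma. The Fourier transform of $(1-\cos\nu|\mathbf x|)/|\mathbf x|^2$ is supported in $\{|\mathbf q|\le|\nu|\}$, where $\hat h=0$. Therefore, pointwise,
$$w_\Omega(t,\mathbf x)\longrightarrow\check g(t)\,w(\mathbf x),\qquad w=h*|\mathbf x|^{-2}.$$
Here $\hat w$ is an arbitrary element of $C_0^\infty(\{|\mathbf q|>\nu_0\})$. Dominated convergence applies to all remaining integrals.

(a) From $\mathcal A_\sigma$ we obtain
$$\int\check g(t)\,\langle\chi,\alpha_t(X(w))\psi\rangle\,dt=0 .$$
Letting $\varphi_2$ approximate a delta function, we may take for $\varphi_1*\varphi_2$ any test function on $(0,\min\{2\Lambda,\nu_0\})$. This interval contains all the energy differences $I_{\rm s}-\bar I$. Hence the matrix element vanishes for all $t$.

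(b) Put $F(t)=2\langle\chi,[\alpha_t(X(w)),B]\psi\rangle$. From $\mathcal M_\sigma^\pm$ we obtain
$$i\int_{\pm\infty}^0\check g(t)F(t)\,dt+\int\check g\,d\varrho=0 .$$
Here $\varrho$ is the compactly supported complex measure arising from $D_1D_2B$. It is the same for both signs.

Each of the two tempered distributions
$$i\mathbb 1_{t<0}F+\varrho\qquad\text{and}\qquad-i\mathbb 1_{t>0}F+\varrho$$
is supported in a half-line, and its Fourier transform vanishes on $(-\nu_0,\nu_0)$. So both distributions are zero. Subtracting them gives $F=0$. Now let $I_0$ increase to $I$.

In both parts, we finally let $\hat w$ concentrate at a point $\mathbf q$. ∎

## 6. The Lie algebra of the Thomson vertices

*Proof of Proposition 5.2.* Let $\mathcal Z$ be the algebra of bounded symmetric functions of $x$, acting by multiplication. Put $\rho_{\mathbf k}=\sum_je^{i\mathbf k\cdot\mathbf x_j}$.

*Step 1: $\rho_{\mathbf k}\in\mathfrak g$ for all $\mathbf k$.* The identity $\sum_l[P_{j,l},[P_{j,l},e^{i\mathbf q\cdot\mathbf x_j}]]=\mathbf q^2e^{i\mathbf q\cdot\mathbf x_j}$ gives
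$$\|e^{-uT_j}e^{i\mathbf q\cdot\mathbf x_j}e^{-uT_j}\|\le\min\{1,C(u|\mathbf q|)^{-2}\}.$$
By (3.3), the $j$-th summand of $|\mathbf q|X_{\mathbf q}$ equals
$$e^{i\mathbf q\cdot\mathbf x_j}\int_0^\infty e^{-uT_j(\mathbf q)/|\mathbf q|}\,e^{-uT_j/|\mathbf q|}\,du .$$
The integral is uniformly bounded. By Subsection 3.4 and dominated convergence, it tends strongly to $1$ as $|\mathbf q|\to\infty$. Likewise, $e^{-i\mathbf q\cdot\mathbf x_j}e^{iH/|\mathbf q|}e^{i\mathbf q\cdot\mathbf x_j}\to e^{i}$ strongly.

We have $X_{\mathbf q}^*=X_{-\mathbf q}$, and terms involving two different electrons tend weakly to zero. It follows that
$$|\mathbf q|^2\,[X_{\mathbf k-\mathbf q},\alpha_{1/|\mathbf q|}(X_{\mathbf q})]\longrightarrow(e^i-e^{-i})\,\rho_{\mathbf k}$$
weakly, with uniformly bounded norms.

*Step 2: Unitaries that preserve $\mathfrak g$.* The set $\mathcal N$ of unitaries $U$ with $U\mathfrak gU^*=\mathfrak g$ is a strongly closed group. It contains $e^{itH}$. By Step 1 and approximation, it also contains $E_M=\exp(iM\sum_j\mathbf n\cdot\mathbf x_j)$ for $M\in\mathbb R$ and $|\mathbf n|=1$.

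Let $\Delta_M=E_M^*TE_M-T$, which is bounded. Trotter's formula shows that $\mathcal N$ contains the unitary groups generated by real linear combinations of the $\Delta_M$, and by $H$ plus such combinations. By Lemma 3.5, as $M\to+\infty$, on $\mathcal D$,
$$\tfrac12(\Delta_M-\Delta_{-M})\to\mathbf n\cdot\mathbf P,\qquad NM-\tfrac12(\Delta_M+\Delta_{-M})\to T .\tag{6.1}$$
The domain $\mathcal D$ is a core for $\mathbf n\cdot\mathbf P$, for $T$, and for $V+H_f=H-T$. By strong resolvent convergence, $e^{i\mathbf b\cdot\mathbf P}$, $e^{itT}$, and $e^{it(V+H_f)}$ belong to $\mathcal N$.

*Step 3: Weyl operators.* Let $S_x(\mathbf k)=\sum_je^{-i\mathbf k\cdot\mathbf x_j}$ and $\phi(f)=a(S_xf)+a^*(S_xf)$. We claim the following.

> If a strongly closed group of unitaries contains all $e^{i\mathbf b\cdot\mathbf P}$ and is invariant under conjugation by $e^{it(V+H_f)}$, then it contains $e^{i\phi(f)}$ for all $f\in\mathcal K$.

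The vectors $f$ all of whose real multiples have this property form a closed real subspace, by the Weyl relations and Trotter's formula. This subspace is invariant under $e^{it\omega}$.

By (2.2), the product of the $e^{i\mathbf b\cdot\mathbf P}$ around a square is the exponential of a sum of magnetic fluxes. Taking high powers for small squares, and conjugating by $e^{i\mathbf y\cdot\mathbf P}$, we see that the subspace contains the components of $i\mathbf k\times\mathbf G_{\mathbf y}$ for all $\mathbf y$.

Suppose that a vector is orthogonal, in the real sense, to all time translates of these components. Since $\omega>0$, it is then orthogonal to them in the complex sense. Varying $\mathbf y$ shows that it is zero. This proves the claim.

In particular, $\mathcal N$ contains the group commutators $\exp(-2i\operatorname{Im}\langle S_xf,S_xf'\rangle)$. Let $f'$ be an imaginary multiple of $f$, and let $|f|^2$ concentrate at a point. We obtain $e^{iF}\in\mathcal N$ for every $F$ in the real span $\mathcal V$ of the functions $x\mapsto|S_x(\mathbf k)|^2$ with $0<|\mathbf k|<\Lambda$.

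*Step 4: $\mathcal Z\subset\mathfrak g$.* Differentiating $e^{itT}\rho_{\mathbf q}e^{-itT}$ shows that $\mathfrak g$ contains
$$[T,\rho_{\mathbf q}]=\sum_je^{i\mathbf q\cdot\mathbf x_j}(T_j(\mathbf q)-T_j).$$
Conjugate this operator by $e^{iM\Phi}$, where $\Phi=\sum_j\mathbf b\cdot\mathbf x_j+F$ and $F\in\mathcal V$. For all but countably many $\mathbf b$, the function $\mathbf u_j=\mathbf b+\nabla_jF$ is non-zero almost everywhere.

Let $Y$ be a weak limit point of the conjugates of $T_j(\mathbf q)-T_j$. Use
$$T_j(\mathbf q)(T_j(\mathbf q)-T_j)+(T_j(\mathbf q)-T_j)T_j=2\mathbf q\cdot\mathbf P_j+\mathbf q^2,$$
conjugate it, and divide by $M$. Lemma 3.5 gives $|\mathbf u_j|Y+Y|\mathbf u_j|=2\mathbf q\cdot\mathbf u_j$. The only bounded solution is $Y=\mathbf q\cdot\mathbf u_j/|\mathbf u_j|$. Therefore
$$\sum_je^{i\mathbf q\cdot\mathbf x_j}\,\frac{\mathbf q\cdot(\mathbf b+\nabla_jF)}{|\mathbf b+\nabla_jF|}\in\mathfrak g\cap\mathcal Z .$$

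Let $\mu\in L^1(\mathbb R^{3N})$ be symmetric and annihilate $\mathfrak g\cap\mathcal Z$. By symmetry, it annihilates the term with $j=1$. The Fourier transform of $\mathbf b\mapsto\mathbf q\cdot\mathbf b/|\mathbf b|$ is a non-zero multiple of $\mathbf q\cdot\boldsymbol\eta/|\boldsymbol\eta|^4$. Taking Fourier transforms in $\mathbf b$ and using continuity, we find
$$\int\mu(x)\exp\big(i\mathbf q\cdot\mathbf x_1+i\boldsymbol\eta\cdot\nabla_1F(x)\big)\,dx=0$$
for all $\mathbf q$, $\boldsymbol\eta$, and $F\in\mathcal V$.

The functions $\boldsymbol\eta\cdot\nabla_1F$ range over all real linear combinations of the sums $\sum_{l\ge2}\sin\mathbf k\cdot(\mathbf x_1-\mathbf x_l)$ with $|\mathbf k|<\Lambda$. By analyticity in $\mathbf k$, countably many of these sums determine the signed measure $\sum_{l\ge2}(\delta_{\mathbf x_1-\mathbf x_l}-\delta_{\mathbf x_l-\mathbf x_1})$. Off a null set, this measure and $\mathbf x_1$ determine the set $\{\mathbf x_2,\dots,\mathbf x_N\}$.

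The exponentials above thus span a ∗-algebra that is weak-∗ dense in the bounded functions symmetric in $\mathbf x_2,\dots,\mathbf x_N$. Hence $\mu=0$, and $\mathcal Z\subset\mathfrak g$.

*Step 5: From commutators to products.* Let $\mathcal U\subset\mathcal N$ be the group generated by the $e^{itT}$ and $e^{it(V+H_f)}$. Let $\mathfrak A$ be the algebra generated by all $U\mathcal ZU^*$ with $U\in\mathcal U$.

The operator $E_M$ commutes with $V+H_f$. By Lemma 3.5, $e^{-itN|M|}E_M^*e^{itT}E_M\to e^{\pm it\mathbf n\cdot\mathbf P}$ strongly as $M\to\pm\infty$. Conjugation by $e^{it\mathbf n\cdot\mathbf P}$ or by $e^{it(V+H_f)}$ preserves $\mathcal Z$. Consequently, for every $B\in\mathfrak A$, the operators $E_M^*BE_M$ converge strongly to elements of $\mathcal Z$ as $M\to\pm\infty$.

Let $B\in\mathfrak A\cap\mathfrak g$ and $F\in\mathcal Z$. By Step 4, $\mathfrak g$ contains
$$[FE_M^*,[E_M,B]]=FB+BF-FE_M^*BE_M-E_MBE_M^*F .$$
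The last two terms converge to elements of $\mathcal Z\subset\mathfrak g$. Thus $FB+BF\in\mathfrak g$. Since also $[F,B]\in\mathfrak g$, we obtain $FB\in\mathfrak g$.

Conjugating by $\mathcal U$, we see that $\mathfrak A\cap\mathfrak g$ is a left ideal of $\mathfrak A$. It contains $1$. Hence $\mathfrak g$ contains the von Neumann algebra $\mathfrak M=\mathfrak A''$.

*Step 6: The commutant of $\mathfrak M$.* Differentiating $e^{itT}E_Me^{-itT}$ shows that $\Delta_M\in\mathfrak M$. By (6.1), $e^{itT}$ and $e^{i\mathbf b\cdot\mathbf P}$ belong to $\mathfrak M$. By Step 3, so does every $e^{i\phi(f)}$.

Let $Y\in\mathfrak M'$. Since $Y$ commutes with $\mathcal Z$, it has a unique representation $Y=\sum_\varsigma y_\varsigma(x)U_\varsigma$. Here the $U_\varsigma$ are the permutation operators, and the $y_\varsigma(x)$ are bounded operators on $\mathcal F$. For almost every $x$, each $y_\varsigma(x)$ commutes with the Weyl operators of a dense subset of $S_x\mathcal K$. The latter space is dense in $\mathcal K$, so $y_\varsigma(x)$ is a scalar.

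Let $O$ be a product of $N$ small balls with disjoint closures. Choose a real $\Phi\in\mathcal Z\cap C_0^\infty$ that equals $\sum_j\mathbf n_j\cdot\mathbf x_j$ on $O$, with arbitrary unit vectors $\mathbf n_j$. The operator $Y$ commutes with $e^{-iM\Phi}Te^{iM\Phi}-NM$. Test this relation with vectors in $\mathcal D$ supported in $O$ and its permuted images, and let $M\to\infty$. Lemma 3.5 gives $\sum_j\mathbf n_j\cdot\nabla_jy_\varsigma=0$ on $O$, in the sense of distributions.

Varying the $\mathbf n_j$ shows that $y_\varsigma$ is constant on $O$. The set of configurations with distinct $\mathbf x_j$ is connected and has full measure, so $y_\varsigma$ is constant. Thus $\mathfrak M'$ is spanned by the permutations, and $\mathfrak M$ is their commutant. Since $\mathfrak M\subset\mathfrak g$ and every element of $\mathfrak g$ commutes with permutations, $\mathfrak g=\mathfrak M$. ∎
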